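\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\on}{\operatorname}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\gr}{\on{gr}}
\newcommand{\dist}{\on{dist}}
\newcommand{\loc}{{\on{loc}}}
\newcommand{\ol}{\overline}
\newcommand{\delbar}{\ol{\partial}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\hh}{\tfrac12}
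\newcommand{\eps}{\epsilon}
\newcommand\Mod[1]{\lVert #1 \rVert}

\begin{document}

\title[Convergence of the heat flow on gauged holomorphic maps]{Convergence of the heat flow on gauged holomorphic maps over K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behavior at infinite time of the gradient flow of the vortex functional. The base is a closed K\"ahler manifold of any dimension, and the target is any compact K\"ahler Hamiltonian $K$-manifold. Although both curvature and holomorphic spheres may bubble, every flow line has finite length. It converges in $L^2$ at the rate $t^{-1/2}\log t$, with no passage to a subsequence and no change of gauge. The limit is the graded object of a Harder--Narasimhan--Seshadri filtration of the initial map, and depends only on its complex gauge orbit. Off the singular set of the filtration, we compute the bubbling set and its multiplicities. This extends the Atiyah--Bott--Bando--Siu description of the Yang--Mills flow to non-linear targets.
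\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

{\em Gauged holomorphic maps} couple a holomorphic principal bundle to a holomorphic section of an associated bundle with K\"ahler fibers. The gauge group acts on them with a moment map, whose zeros are the {\em vortices} and whose squared $L^2$ norm is the {\em vortex functional}. Venugopalan \cite{V} constructed the gradient flow of this functional over a Riemann surface. She showed that it converges modulo sphere bubbling, along a sequence of times and after gauge transformations. She proved that the limit is unique when the surface has boundary or the energy is small, and left open the Morse stratification of a closed surface. In this paper the base is a closed K\"ahler manifold of arbitrary dimension. We show that every flow line converges, we identify its limit, and we locate the bubbling.

The model is the flow of $|\Phi|^2$ on a finite-dimensional K\"ahler manifold with moment map $\Phi$, see Kirwan \cite{Kirwan} and Chen--Sun \cite{CS}. There the limit of a flow line is reached by two degenerations along one-parameter subgroups. The first is the most destabilizing one and labels the Morse stratum. The second leads to a polystable point.

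Atiyah and Bott \cite{AB} proposed the same picture for the Yang--Mills flow over a Riemann surface, where the two degenerations are the Harder--Narasimhan and Seshadri filtrations. It was established by Daskalopoulos \cite{Daska} and R{\aa}de \cite{Rade}, and for Higgs bundles by Wilkin \cite{Wilkin}. In higher dimensions curvature can concentrate. Bando and Siu \cite{BS} conjectured that every Uhlenbeck limit of the flow is still the graded object, away from codimension two. This was proved by Daskalopoulos--Wentworth \cite{DW} for surfaces and by Jacob \cite{Jacob} and Sibley \cite{Sibley} in general. Sibley and Wentworth \cite{SW} identified the concentration set. Lam \cite{Lam} has obtained finer asymptotics when the graded object is locally free.

Less is known for non-linear targets. Mundet \cite{Mund} proved the Hitchin--Kobayashi correspondence for stable pairs, and Lin \cite{Lin} proved long time existence of the flow, both in all dimensions. Bruasse and Teleman \cite{BT} studied optimal destabilizing vectors, and Halpern-Leistner and Herrero \cite{HH} constructed the algebraic Harder--Narasimhan stratification over a curve. The closest result to ours is that of Trautwein \cite{Tr}. He proves convergence and uniqueness of the limit over a Riemann surface, for a real analytic target with no holomorphic spheres. The last hypothesis prevents bubbling, and it excludes every compact target with a non-trivial action.

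We turn to precise statements. Let $(M,\omega)$ be a closed connected K\"ahler manifold of complex dimension $n$. Let $K$ be a compact connected Lie group with complexification $G$ and an invariant inner product on $\kk$, and let $P\to M$ be a principal $K$-bundle. Let $(X,\omega_X,J)$ be a compact K\"ahler $K$-manifold with moment map $\Phi:X\to\kk$, and write $\Phi^\xi=\lan\Phi,\xi\ran$. A gauged holomorphic map is a smooth pair $\x=(A,u)$, where $A$ is a connection on $P$ with $F_A^{0,2}=0$ and $u$ is a section of $P(X)$ with $\delbar_Au=0$. Put
$$\mu(\x):=\Lambda F_A+\Phi(u).$$
The {\em heat flow} is the downward gradient flow of $\hh\Mod{\mu}^2_{L^2}$. It moves in an orbit of the complex gauge group $\G$:
\begin{equation}\label{eq:flow}
\x_t=(A_t,u_t)=g_t\x_0,\qquad \dot g_tg_t^{-1}=-i\mu(\x_t),\qquad g_0=\on{Id}.
\end{equation}
Integrals of functions and $L^2$ norms refer to the volume measure normalized to have mass one. We fix $p>2n$, and set $m:=\lim_{t\to\infty}\Mod{\mu(\x_t)}_{L^2}$.

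\begin{theorem}\label{thm:conv}{\rm(Convergence of flow)}
For every gauged holomorphic map $\x_0$ there is a constant $C$ such that, for $t\ge2$,
$$\Mod{\mu(\x_t)}^2_{L^2}-m^2\le C\,\frac{(\log t)^2}{t^2},\qquad
\int_t^\infty\Mod{\dot\x_{t'}}_{L^2}\,dt'\le C\,\frac{\log t}{\sqrt t}.$$
In particular $\x_t$ converges in $L^2(M)$ to a pair $\x_\infty=(A_\infty,u_\infty)$.
\end{theorem}

The powers of $t$ are optimal. They are attained by constant maps to $\P^1$, when $K=S^1$ and $\Phi$ vanishes at a pole.

The limit is described by {\em filtrations}, which are discussed in Section \ref{subsec:filt}. A filtration is a holomorphic parabolic reduction with weights, defined off an analytic set $S$ of codimension at least two. We record it as a section $\eta$ of $P(\kk)$ over $M\setminus S$ whose conjugacy class is constant. Its {\em graded object} and {\em weight} are
$$\gr_\eta\x_0=(A^+,u^+):=\lim_{\theta\to\infty}e^{i\theta\eta}\x_0,\qquad
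w(\eta):=\int_M\lan\mu(\gr_\eta\x_0),\eta\ran,$$
where the limit is pointwise. The weights of $\eta$ can be varied in a polyhedral cone without changing the graded object (Section \ref{subsec:ham}).

\begin{definition}\label{def:hns}
A filtration $\eta$ is a {\em Harder--Narasimhan--Seshadri (HNS) filtration} if
$$\mu(e^{i\sigma}\gr_\eta\x_0)=-\tau\quad\text{almost everywhere},$$
for some $\tau$ in the closure of the cone of $\eta$ and some section $\sigma\in W^{2,p}_\loc(M\setminus S,P(\kk))$ with $[\sigma,\eta]=0$ and $|\sigma|\le C(1+|\log\dist(\cdot,S)|)$.
\end{definition}

When $K=U(r)$ and $X$ is a point, this says that the graded pieces carry Hermitian--Einstein metrics, and $\tau$ records their slopes.

\begin{theorem}\label{thm:limit}{\rm(Identification of the limit)}
\begin{enumerate}
\item[(a)] Every gauged holomorphic map $\x_0$ has an HNS filtration.
\item[(b)] For any HNS filtration, $\x_\infty=k\,e^{i\sigma}\gr_\eta\x_0$ for a unitary gauge transformation $k\in W^{1,2}_\loc(M\setminus S)$. Up to such gauge transformations, $\x_\infty$ depends only on the orbit $\G\x_0$.
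\item[(c)] Write $g_t=k_te^{is_t}$ with $k_t$ unitary. Then $\Mod{s_t-t\tau}_{L^2}\le C\log t$ for $t\ge2$, and
$$|\tau|=m=\inf_{g\in\G}\Mod{\mu(g\x_0)}_{L^2}.$$
Every filtration $\zeta$ satisfies $w(\zeta)\ge-m|\zeta|$. If $m>0$ and $\zeta\ne0$, equality holds exactly when $\zeta$ is a positive multiple of $\tau$.
\end{enumerate}
\end{theorem}

Thus $\tau$ is the Harder--Narasimhan filtration. The Morse partition of the space of gauged holomorphic maps, by the conjugacy class of $\mu(\x_\infty)$, is therefore the partition by Harder--Narasimhan type.

As in \cite{V}, call $z\in M$ a {\em bubbling point} if $|d_{A_{t_j}}u_{t_j}(z_j)|\to\infty$ for some $t_j\to\infty$ and $z_j\to z$. The function $\Phi^\eta(u^+)$ takes finitely many values on $M\setminus S$. Let $H$ be the largest, and put
\begin{equation}\label{eq:psi}
\begin{gathered}
Z:=\{z\in M\setminus S:\Phi^\eta(u^+(z))<H\},\\
\psi:=\int_0^\infty\big(H-\Phi^\eta(e^{i\theta\eta}u_0)\big)\,d\theta .
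\end{gathered}
\end{equation}
So $Z=\{\psi=\infty\}$ is the set where $u_0$ leaves its generic Bia{\l}ynicki-Birula stratum. We will see that $-\psi$ is quasi-plurisubharmonic.

\begin{theorem}\label{thm:bubble}{\rm(The bubbling set)}
Let $\eta$ be an HNS filtration of $\x_0$.
\begin{enumerate}
\item[(a)] The curvature $F_{A_t}$ is bounded in $L^p$ on compact subsets of $M\setminus S$.
\item[(b)] The set of bubbling points in $M\setminus S$ is exactly $Z$, and $S\cup Z$ is a proper analytic subset of $M$.
\item[(c)] On compact subsets of $M\setminus(S\cup Z)$, $\x_t$ converges smoothly to $\x_\infty$, and $\x_\infty$ satisfies the critical point equations.
\item[(d)] Let $Z_1,\dots,Z_r$ be the components of $Z$ of codimension one, and let $\nu_j>0$ be the generic Lelong number of $dd^c(-\psi)$ along $Z_j$. As measures on $M\setminus S$,
$$\hh|d_{A_t}u_t|^2\frac{\omega^n}{n!}\ \rightharpoonup\
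\hh|d_{A_\infty}u_\infty|^2\frac{\omega^n}{n!}+\sum_j\nu_j\,[Z_j]\wedge\frac{\omega^{n-1}}{(n-1)!}.$$
\end{enumerate}
\end{theorem}

For example, let $X=\P(V)$ with $\omega_X=dd^c\log|v|$. Then $u_0$ is a line subbundle of $P\times_KV$. The set $Z$ is the zero set of its leading term with respect to the filtration, and $\nu_j/2\pi$ is the order of vanishing along $Z_j$.

\begin{theorem}\label{thm:vs}{\rm(Vector space target)}
Let $X$ be a unitary representation of $K$ whose moment map is proper or homogeneous. Then Theorems \ref{thm:conv}, \ref{thm:limit} and \ref{thm:bubble} hold, and $Z$ is empty.
\end{theorem}

Polystability of the graded object is expressed here by the existence of $\sigma$, and we do not give a numerical test for it. Nor do we study the bubble trees themselves, or the energy lost along $S$.

The convergence proofs in \cite{Rade,Wilkin,Tr} use a {\L}ojasiewicz--Simon inequality near a smooth critical point. Bubbling keeps the flow out of such neighborhoods, so we first identify one subsequential limit and then deduce convergence. To identify it, we rescale $g_t$ as Donaldson does in \cite{Do:ASD}, but in enough irreducible representations at once. This amounts to taking a limit in a compactification of $G$ of the kind found in \cite{DP}. The result is a filtration of $\x_0$, an opposite filtration of the limit, and an isomorphism between the graded bundles. A weight identity, together with an inequality for broken trajectories in $X$, forces this isomorphism to match the sections.

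From the filtration we build approximate flow lines, which are singular along $S$. They play the role of the approximate critical structures of \cite{DW}, but their error is exponentially small in their distance from $\x_0$. The decay rate then follows from the regularization estimate for convex gradient flows \cite[Theorem 4.3.2]{AGS}, whose proof we adapt to singular comparison points.

Section \ref{sec:prelim} contains the finite-dimensional lemma and the formulas that we need. Section \ref{sec:flow} constructs the HNS filtration. Section \ref{sec:conv} proves Theorems \ref{thm:conv}, \ref{thm:limit} and \ref{thm:bubble}, and Section \ref{sec:vs} proves Theorem \ref{thm:vs}. The analytic results that we quote are stated in the appendix.

\section{Preliminaries}\label{sec:prelim}

Positive constants $C$ and $c$ may change from line to line.

\subsection{Hamiltonian actions on K\"ahler manifolds}\label{subsec:ham}
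Our convention is $d\Phi^\xi=\iota_{\xi_X}\omega_X$. Then $e^{i\theta\xi}$ is the upward gradient flow of the Morse--Bott function $\Phi^\xi$, and $e^{i\xi}$ acts on $X$ with Lipschitz constant at most $e^{C|\xi|}$. The Kempf--Ness function $\Psi:X\times G\to\R$ satisfies (see \cite[Section 3]{Mund})
$$\Psi(x,ke^{is})=\int_0^1\Phi^s(e^{i\theta s}x)\,d\theta,\qquad
\Psi(x,g'g)=\Psi(x,g)+\Psi(gx,g').$$

Fix a maximal torus $\mathbb T\subset K$ and a closed Weyl chamber $\ttt_+\subset\ttt\cong\ttt^*$. Weights are normalized so that $i\xi$ acts on a vector of weight $\alpha$ by the real number $\alpha(\xi)$. Let $\W$ be the finite set consisting of the roots and of the weights of $\mathbb T$ on the tangent spaces at its fixed points in $X$. A {\em cone} is a non-empty subset of $\ttt$ obtained by prescribing the sign ($+$, $-$ or $0$) of each $\alpha\in\W$.

\begin{lemma}\label{lem:cone}{\rm(Trajectories in a cone of directions)}
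Let $\cc$ be a cone and $\eta\in\cc$. For $x\in X$ put $x^\pm:=\lim_{\theta\to\pm\infty}e^{i\theta\eta}x$.
\begin{enumerate}
\item[(a)] The points $x^\pm$ do not depend on $\eta\in\cc$. For $\zeta\in\ol\cc$ we have $\lim_{\theta\to\infty}\Phi^\zeta(e^{i\theta\zeta}x)=\Phi^\zeta(x^+)$.
\item[(b)] Let $\psi_X(x):=\int_0^\infty(\Phi^\eta(x^+)-\Phi^\eta(e^{i\theta\eta}x))\,d\theta$. For all $x\in X$, $\zeta\in\ol\cc$ and $\theta\ge0$,
$$\dist(e^{i(\theta\eta+\zeta)}x,x^+)\le Ce^{C\psi_X(x)-c\theta}.$$
\item[(c)] Let $\zeta_j\in\cc$ satisfy $|\alpha(\zeta_j)|\to\infty$ for each $\alpha\in\W$ that does not vanish on $\cc$. If $x_j\to x$ and $e^{i\zeta_j}x_j\to y$, then $\Phi^\eta(x^+)\le\Phi^\eta(y^-)$. Equality implies $x^+=y^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
The span of $\cc$ is the Lie algebra of a subtorus $\mathbb T'$. Each component $F$ of the zero set of $\eta_X$ contains a fixed point of $\mathbb T$. At that point the weights tangent to $F$ vanish on $\eta$, hence on $\cc$, and the normal weights do not. So $\mathbb T'$ fixes $F$, and each normal weight has a constant non-zero sign on $\cc$. Near any point of $F$ we may therefore linearize the action of $\mathbb T'$ in holomorphic coordinates $(z_-,z_0,z_+)$, ranging over a product of balls. In such a chart the flow of any $\zeta\in\ol\cc$ fixes $z_0$, does not increase $|z_-|$ and does not decrease $|z_+|$. For $\zeta\in\cc$ it contracts $z_-$ and expands $z_+$ exponentially.

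(a) For large $\theta_0$ the point $e^{i\theta_0\eta}x$ has the form $(z_-,0,0)$ in the chart centered at $x^+$. Since the flows commute, $x^+$ is the limit for every direction in $\cc$. The same holds for $x^-$. It also follows that $y:=\lim e^{i\theta\zeta}x$ satisfies $y^+=x^+$. The $\eta$-trajectory of $y$ consists of critical points of $\Phi^\zeta$, so $\Phi^\zeta(y)=\Phi^\zeta(x^+)$.

(b) Let $\delta(\theta)$ be the integrand defining $\psi_X(x)$. Where $\Phi^\eta$ is close to a critical value $v$, we have $|\nabla\Phi^\eta|^2\ge c|\Phi^\eta-v|$. So if $\delta(\theta_0)\le\delta_0$ and $\delta_0$ is small, the trajectory after time $\theta_0$ has length at most $C\delta_0^{1/2}$. Cover the zero set of $\eta_X$ by finitely many charts. For a suitable $\delta_0$ independent of $x$, this part of the trajectory lies in one of them, and then $z_+=0$ on it. As $\delta$ decreases, we can take $\theta_0=\psi_X(x)/\delta_0$. The estimate follows from the linear model when $\theta\ge\theta_0$, and from the finite diameter of $X$ otherwise.

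(c) The function $f(x):=\Phi^\eta(x^+)$ takes finitely many values. We first prove the following claim by downward induction on $f(x)$.

{\em If $\zeta_j\in\ol\cc$ is any sequence, $x_j\to x$ and $e^{i\zeta_j}x_j\to y$, then either $y^+=x^+$ or $f(y)>f(x)$.}

Use the chart centered at $x^+$, and fix a small $r>0$. The points $(0,0,z_+)$ with $|z_+|=r$ flow backward to $x^+$, so $\Phi^\eta>f(x)$ there. By continuity, this remains true at $(z_-,0,z_+)$ for $|z_-|\le r'$, if $r'$ is small. Hence $f>f(x)$ on
$$B:=\{|z_-|\le r',\ z_0=0,\ 0<|z_+|\le r\}.$$
After applying a fixed $e^{i\theta_0\eta}$ to all the points, we may assume $x=(z_-,0,0)$ with $|z_-|<r'$. Consider the paths $e^{i\theta\zeta_j}x_j$, $0\le\theta\le1$. If infinitely many of them stay in $\{|z_+|<r\}$, then either $y\in B$ or $y=(z'_-,0,0)$, and the claim holds. Otherwise they first reach $|z_+|=r$ at times $\theta_j$, at points that subconverge to some $x'\in B$. The induction hypothesis applies to these points and the sequence $(1-\theta_j)\zeta_j$. It gives $f(y)\ge f(x')>f(x)$. This proves the claim.

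Under the hypotheses of (c), for each fixed $\theta$ we have $\zeta_j-\theta\eta\in\cc$ for large $j$, and $e^{i(\zeta_j-\theta\eta)}x_j\to e^{-i\theta\eta}y$. A diagonal argument gives $\zeta_j'\in\cc$ with $e^{i\zeta'_j}x_j\to y^-$. Now apply the claim with $y^-$ in place of $y$.
\end{proof}

\subsection{Gauged holomorphic maps}
Put $d^c=i(\delbar-\partial)$ and $\Delta=\Lambda dd^c=-d^*d$. A gauged holomorphic map determines two closed forms on $M$:
$$\varpi(\x):=\omega_X(d_Au,d_Au)-\lan\Phi(u),F_A\ran,\qquad\Theta(\x):=\lan F_A\wedge F_A\ran.$$
Locally $\varpi=u^*\omega_X-d\lan\Phi(u),A\ran$. The $(1,1)$-form $\omega_X(d_Au,d_Au)$ is non-negative and has trace $\hh|d_Au|^2$. For $n\ge2$,
\begin{equation}\label{eq:cw}
\Theta\wedge\frac{\omega^{n-2}}{(n-2)!}=(|\Lambda F_A|^2-|F_A|^2)\frac{\omega^n}{n!}.
\end{equation}

Complex gauge transformations act by $\delbar_{gA}=g\circ\delbar_A\circ g^{-1}$ and $u\mapsto gu$. For a section $\xi$ of $P(\kk)$, the infinitesimal action of $i\xi$ is $\delta A=-d_A^c\xi$, $\delta u=J\xi_u$. Using $\delbar_Au=0$ and the Bianchi identity, we get
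\begin{equation}\label{eq:var}
\begin{gathered}
\delta\varpi=d\big(\omega_X(\delta u,d_Au)-\lan\Phi(u),\delta A\ran\big)=dd^c\Phi^\xi(u),\\
\delta\Theta=-2dd^c\lan\xi,F_A\ran,\qquad \lan\delta\Phi(u),\xi\ran=|\xi_u|^2,\\
\lan\delta F_A,\xi\ran=-\hh dd^c|\xi|^2+\lan d_A\xi\wedge d^c_A\xi\ran .
\end{gathered}
\end{equation}
We also have
\begin{equation}\label{eq:dbound}
|d\Phi^\xi(u)|+|d\lan\xi,F_A\ran|\le C(1+|d_Au|+|F_A|)(|d_A\xi|+|\xi_u|).
\end{equation}
Integrating the first formula in \eqref{eq:var} gives, on any complex manifold,
\begin{equation}\label{eq:pot}
\varpi(g\x)-\varpi(\x)=dd^c\Psi(u,g).
\end{equation}
By approximation, these formulas and those below hold for gauge transformations of class $W^{2,p}$.

\begin{lemma}\label{lem:geod}{\rm(Estimates along a geodesic)}
Let $\x=(A,u)$ and $\y=e^{is}\x$ be defined on an open subset of $M$. Put $(A^\theta,u^\theta):=e^{i\theta s}\x$ and
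$$q(\theta):=|d_{A^\theta}s|^2+|s_{u^\theta}|^2,\qquad Q:=\int_0^1q(\theta)\,d\theta.$$
\begin{enumerate}
\item[(a)] $\lan\mu(\y)-\mu(\x),s\ran=-\hh\Delta|s|^2+Q$.
\item[(b)] $\Delta|s|\ge-|\mu(\y)-\mu(\x)|$ weakly. For Lipschitz $\chi$ of compact support,
$$\int\chi^2Q\le2\int\chi^2|s|\,|\mu(\y)-\mu(\x)|+4\int|s|^2|d\chi|^2.$$
\item[(c)] $q(0)\le C(1+|s|)Q$ and $|A^1-A|^2+\dist(u^1,u)^2\le Q$.
\item[(d)] The pairing of $\varpi(\y)-\varpi(\x)$, or of $\Theta(\y)-\Theta(\x)$, with a test form $\Xi$ is bounded by
$$C_\Xi\int_{\on{supp}\Xi}\Big(Q+q(0)^{1/2}(1+|d_Au|+|F_A|)\Big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the integral of the last two formulas in \eqref{eq:var}. Part (b) follows from (a) and the inequality $Q\ge|d|s||^2$. Next, $\delbar_{A^\theta}s=\Ad(e^{i\theta s})\delbar_As$ and $s_{u^\theta}=(e^{i\theta s})_*s_u$. So $q(\theta)\ge e^{-C\theta|s|}q(0)$. Since $q^{1/2}$ is also the speed of the path $(A^\theta,u^\theta)$, we get (c). Finally, \eqref{eq:var} and Taylor's formula give
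$$\varpi(\y)-\varpi(\x)=dd^c(\Phi^s(u)+r_1),\qquad
\Theta(\y)-\Theta(\x)=-2dd^c(\lan s,F_A\ran+r_2),$$
with $|r_1|+|r_2|\le CQ$. Here the term $dd^c|s|^2$ has been killed by $dd^c$. Integrate by parts once on the leading terms and twice on the remainders, and use \eqref{eq:dbound}.
\end{proof}

Taking $X$ to be a point gives the same statements for connections alone.

The pairs that we compare will be given as $\x=g\x_0$ and $\y=g'\x_0$ with specified $g$ and $g'$. Writing $g'g^{-1}=ke^{is}$, we set $\rho(\x,\y):=|s|$. This is the pointwise distance in the non-positively curved space $K\backslash G$. If $\dot gg^{-1}=i\xi$ and $\dot g'g'^{-1}=i\xi'$, the first variation formula reads
\begin{equation}\label{eq:first}
\hh\partial_t|s|^2=\lan\Ad_k^{-1}\xi'-\xi,s\ran.
\end{equation}
The integral of the moment map \cite{Do:ASD,Mund} is a function $\M$ on $\G$, which we write as a function of $g\x_0$. It is invariant under unitary gauge transformations, and its derivative in the direction $i\xi$ is $\int\lan\mu,\xi\ran$. By \eqref{eq:var},
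\begin{equation}\label{eq:M}
\M(e^{is}\x)-\M(\x)=\int_M\lan\mu(\x),s\ran+\int_M\int_0^1(1-\theta)q(\theta)\,d\theta\ \ge\ \int_M\lan\mu(\x),s\ran.
\end{equation}

\subsection{Filtrations}\label{subsec:filt}
Let $\eta\in\ttt_+$. Denote by $L\subset G$ its centralizer, and by $\uu$ the sum of the negative eigenspaces of $\on{ad}(i\eta)$. Then $G(\eta):=L\exp\uu$ is parabolic, and $G/G(\eta)$ is the adjoint $K$-orbit of $\eta$.

\begin{definition}
A {\em filtration} of $\x=(A,u)$ of type $\eta$ is a holomorphic reduction of $(P_\C,\delbar_A)$ to $G(\eta)$ over $M\setminus S$, where $S$ is analytic of codimension at least two.
\end{definition}

Such a reduction turns every $\zeta\in\ttt$ centralized by $L$ into a section of $P(\kk)$ over $M\setminus S$, which we also call $\zeta$. If $\zeta\in\ttt_+$, this section is again a filtration. This applies in particular to every $\zeta$ in the closure of the cone $\cc$ of $\eta$. We have $\delbar_A=\delbar_{A^+}+\beta$, where $A^+$ is an integrable connection preserving $\eta$ and $\beta$ is a $(0,1)$-form with values in $\uu$. The transformation $e^{i\theta\eta}$ fixes $A^+$ and contracts $\beta$ exponentially. For $\zeta\in\ttt_+$ centralized by $L$,
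\begin{equation}\label{eq:mono}
\lan\Lambda F_{A^+},\zeta\ran=\lan\Lambda F_A,\zeta\ran+\int_0^\infty|d_{e^{i\theta\zeta}A}\zeta|^2\,d\theta.
\end{equation}
Indeed, \eqref{eq:var} gives this formula with $\lim e^{i\theta\zeta}A$ in place of $A^+$. These two connections differ by a form that commutes with $\zeta$ and is orthogonal to $\zeta$, so their curvatures have the same pairing with $\zeta$.

By Levi's extension theorem the reduction is meromorphic on $M$. By Hironaka's theorem it becomes holomorphic on a smooth modification $\pi:\tilde M\to M$ that is an isomorphism over $M\setminus S$. Thus $\eta$, $A^+$ and $\beta$ are smooth on $\tilde M$.

Regularizing the distance to $S$, choose a smooth function $\varphi\ge1$ on $M\setminus S$ that differs from $-\log\dist(\cdot,S)$ by a bounded amount and satisfies $|d\varphi|^2+|\nabla d\varphi|\le Ce^{2\varphi}$. If $S$ is empty, take $\varphi=1$. As $S$ has real codimension at least four, $\on{vol}\{\varphi\ge r\}\le Ce^{-4r}$. So there are cut-off functions $\chi_r$, equal to $1$ on $\{\varphi\le r\}$ and to $0$ on $\{\varphi\ge r+1\}$, with
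\begin{equation}\label{eq:cut}
\int_M\varphi^2\big(|d\chi_r|^2+|\Delta\chi_r|\big)\to0\quad\text{as }r\to\infty.
\end{equation}
The {\L}ojasiewicz inequality for the Jacobian of $\pi$ gives
\begin{equation}\label{eq:poly}
|\beta|+|\partial_{A^+}\beta|+|F_{A^+}|\le Ce^{C\varphi}.
\end{equation}

An element $g\in\G$ carries the reduction to a filtration $\eta_g$ of $g\x$. Write $g=ke^{i\sigma_g}\exp(\upsilon)$, where $k$ is unitary, $\sigma_g$ is a section of $P(\kk)$ commuting with $\eta$, and $\upsilon$ takes values in $\uu$. Then $\sigma_g$ is bounded, and
\begin{equation}\label{eq:transport}
\eta_g=\Ad_k\eta,\qquad\gr_{\eta_g}(g\x)=ke^{i\sigma_g}\gr_\eta\x.
\end{equation}

\begin{lemma}\label{lem:filt}
Let $\eta$ be a filtration of $\x_0$ with cone $\cc$.
\begin{enumerate}
\item[(a)] The weight $w$ is linear on $\ol\cc$. For every $g\in\G$,
$$w(\eta)\ge\int_M\lan\mu(g\x_0),\eta_g\ran\ge-|\eta|\,\Mod{\mu(g\x_0)}_{L^2}.$$
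\item[(b)] The function $-\psi$ of \eqref{eq:psi} extends to a quasi-plurisubharmonic function on $\tilde M$, and $e^{\delta\psi}$ is integrable for some $\delta>0$. For each $\zeta\in\ol\cc$ the function $\Phi^\zeta(u^+)$ is constant almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:cone}(a) and the remark after \eqref{eq:mono}, we have $w(\zeta)=\int\lan\Lambda F_{A^+}+\Phi(u^+),\zeta\ran$ for $\zeta\in\ol\cc$. This is linear in $\zeta$. For $g=\on{Id}$ the inequality follows from \eqref{eq:mono} and $\Phi^\eta(u^+)\ge\Phi^\eta(u_0)$. It remains to see that $w(\eta_g)=w(\eta)$. The form $\lan F_{A^+},\eta\ran$ is a real combination of Chern forms of line bundles on $\tilde M$, associated to characters of $G(\eta)$. The action of $g$ changes only their metrics, so the integral against $\pi^*\omega^{n-1}$ is unchanged. The function $\Phi^\eta(u^+)$ is unchanged by \eqref{eq:transport}, because $L$ preserves each critical component of $\Phi^\eta$.

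(b) Work on $\tilde M$. The smooth functions $\Psi(u_0,e^{i\theta\eta})-\theta H$ decrease to $-\psi$. The connections $e^{i\theta\eta}A_0$ converge smoothly, so the forms $\varpi(e^{i\theta\eta}\x_0)$ are uniformly bounded below. By \eqref{eq:pot}, so is $dd^c$ of our functions. Their limit is finite at any point where the maximum $H$ is attained, since trajectories converge exponentially. Hence $-\psi$ is quasi-plurisubharmonic, and Proposition \ref{prop:cx}(c) gives $\delta$. In particular $\Phi^\eta(u^+)=H$ almost everywhere. The same argument applies to $\eta+\zeta\in\cc$, which has the same $u^+$. Subtracting proves the last assertion.
\end{proof}

\section{Heat flow}\label{sec:flow}

\subsection{Estimates along a flow line}
Along the flow, \eqref{eq:var} gives
$$\hh(\partial_t-\Delta)|\mu|^2=-|d_A\mu|^2-|\mu_u|^2=-|\dot\x|^2.$$
So $\mu(\x_t)$ and $\Lambda F_{A_t}$ are uniformly bounded, and $\rho(\x_t,\x_{t'})\le C|t-t'|$. The cohomology classes of $\varpi$ and $\Theta$ are constant, so
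\begin{equation}\label{eq:energy}
\Mod{F_{A_t}}_{L^2}+\Mod{d_{A_t}u_t}_{L^2}\le C.
\end{equation}
The function $a(t):=\Mod{\mu(\x_t)}_{L^2}$ decreases to $m$, and
\begin{equation}\label{eq:diss}
\frac d{dt}a^2=-2\Mod{\dot\x}^2_{L^2},\qquad\frac d{dt}\M(\x_t)=-a^2.
\end{equation}

In a local holomorphic trivialization we can write $\x_t=\tilde g_t(d,v)$, where $d$ is the trivial connection and $v$ is a fixed holomorphic map to $X$. In a faithful representation, $h=\tilde g_t^*\tilde g_t$ solves a semilinear system
\begin{equation}\label{eq:h}
(\partial_t-\Delta)h=\mathcal N(z,v,h,dh)
\end{equation}
with $\mathcal N$ smooth. Suppose that $h$ and $h^{-1}$ are bounded on a time interval. Then Proposition \ref{prop:bs} bounds $dh$, and parabolic regularity bounds all higher derivatives in the interior. This is one way to see that the flow exists for all time, as proved in \cite{Lin}.

The next lemma selects times at which the flow moves almost radially away from its starting point.

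\begin{lemma}\label{lem:times}
Write $g_t=e^{i\xi_t}k_t$ with $k_t$ unitary. Then $\Mod{\xi_t}_{L^2}/t\to m$, and there are times $t_j\to\infty$ with $\Mod{\mu(\x_{t_j})+\xi_{t_j}/t_j}_{L^2}\to0$.
\end{lemma}

\begin{proof}
Put $D(t):=\Mod{\xi_t}_{L^2}=\Mod{\rho(\x_0,\x_t)}_{L^2}$. Then $D(T)\le\int_0^Ta$. By \eqref{eq:M} and \eqref{eq:diss}, for $t<T$,
$$m^2(T-t)\le\M(\x_t)-\M(\x_T)\le a(t)(D(T)+D(t)).$$
Letting $T\to\infty$ and then $t\to\infty$, we find $D(T)/T\to m$. By \eqref{eq:first}, $(D^2)'=-2\int\lan\mu,\xi_t\ran$. Therefore
$$\int_T^{2T}\Mod{\mu+\xi_t/t}_{L^2}^2\,dt=\int_T^{2T}a^2\,dt-\Big[\frac{D^2}t\Big]_T^{2T}=o(T).\qedhere$$
\end{proof}

\subsection{Existence of a Harder--Narasimhan--Seshadri filtration}

\begin{proposition}\label{prop:exist}
The map $\x_0$ has an HNS filtration for which $|\tau|=m$ and $w(\tau)=-m^2$.
\end{proposition}

\begin{proof}
We start from the times $t_j$ of Lemma \ref{lem:times}, write $g_j=g_{t_j}$, and pass to subsequences freely.

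{\sc Step 1}: {\em A subsequential limit.}\\
By Proposition \ref{prop:uh} there is a closed set $\Sigma$ of finite $(2n-4)$-dimensional measure, and a connection $A_*$ on a bundle $P_*\to M\setminus\Sigma$, such that $A_{t_j}\rightharpoonup A_*$ in $W^{1,p}_\loc$ after unitary identifications. We absorb these identifications into $g_j$. By \eqref{eq:energy} and Rellich's theorem, $u_{t_j}$ converges almost everywhere to a section $u_*$. Put $\x_*=(A_*,u_*)$. Then $\Lambda F_{A_*}$ is bounded and $\mu(\x_{t_j})\rightharpoonup\mu(\x_*)$.

{\sc Step 2}: {\em The asymptotics of $g_j$.}\\
Let $\D$ be a finite set generating the monoid of dominant weights. For $\lambda\in\D$ let $V_\lambda$ be the irreducible representation of highest weight $\lambda$. Let $E^\lambda$ and $E_*^\lambda$ be the associated bundles, with the holomorphic structures given by $A_0$ and $A_*$. The homomorphism $g_j^\lambda$ induced by $g_j$ is holomorphic with respect to $A_0$ and $A_{t_j}$. Since $\Lambda F_{A_{t_j}}$ is bounded, $\Delta|g_j^\lambda|^2\ge-C|g_j^\lambda|^2$ on $M$, and so $\sup|g^\lambda_j|\le C\Mod{g_j^\lambda}_{L^2}$. By elliptic estimates, $g_j^\lambda/\sup|g_j^\lambda|$ converges locally uniformly on $M\setminus\Sigma$ to a bounded holomorphic homomorphism $f_\lambda:E^\lambda\to E_*^\lambda$. It is non-zero by dominated convergence.

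Let $U\subset M\setminus\Sigma$ be the open set where no $f_\lambda$ vanishes. As $M\setminus\Sigma$ is connected, $M\setminus U$ is the union of $\Sigma$ and a proper analytic subset of $M\setminus\Sigma$. So it is a closed polar set.

At each point, use unitary frames to write $g_j=k_je^{i\kappa_j}k_j'^{-1}$ with $\kappa_j\in\ttt_+$. The operator norm of $g_j^\lambda$ is $e^{\lambda(\kappa_j)}$. Fix $z_0\in U$. Since $\D$ spans $\ttt^*$, the difference $\kappa_j-\kappa_j(z_0)$ converges on $U$. We may assume that $\alpha(\kappa_j(z_0))$ converges in $[-\infty,\infty]$ for each $\alpha\in\W$. Let $\zeta_j$ be the orthogonal projection of $\kappa_j(z_0)$ to the common kernel of those $\alpha$ for which the limit is finite. Then
$$\kappa_j-\zeta_j\to b\quad\text{on }U$$
for some $b:U\to\ttt$. For large $j$ the $\zeta_j$ lie in a single cone $\cc\subset\ttt_+$, and they satisfy the hypothesis of Lemma \ref{lem:cone}(c). Since $|\kappa_j|\le Ct_j$, we may assume $\zeta_j/t_j\to\tau\in\ol\cc$.

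Let $L$ be the centralizer of $\cc$. Then $b$ is dominant for $L$. On $V_\lambda$, the operators $e^{-\lambda(\zeta_j)}e^{i\zeta_j}$ converge to the orthogonal projection $\Pi_\lambda$ onto the $L$-submodule generated by a highest weight vector. So after multiplying $f_\lambda$ by a positive constant, we have on $U$
\begin{equation}\label{eq:f}
f_\lambda=k\,e^{ib}\,\Pi_\lambda\,k'^{-1},
\end{equation}
where $(k,k')$ is any limit point of $(k_j,k_j')$.

{\sc Step 3}: {\em Two opposite filtrations.}\\
Let $\D'\subset\D$ consist of the weights that are characters of $L$. They generate the face of $\ttt_+$ that contains $\cc$ in its relative interior. So every $\eta\in\cc$ can be written as
\begin{equation}\label{eq:pos}
\eta=\sum_{\lambda\in\D'}c_\lambda\lambda\quad\text{with all }c_\lambda>0.
\end{equation}
For $\lambda\in\D'$, the map $f_\lambda$ has rank one on $U$. By \eqref{eq:f}, the kernels of these maps define a holomorphic reduction of $(P_\C,\delbar_{A_0})$ to $G(\eta)$ over $U$, with associated section $\Ad_{k'}\eta$. This reduction is meromorphic on $M\setminus\Sigma$, hence on $M$ by Proposition \ref{prop:cx}(a). It is therefore holomorphic off an analytic set $S\subset M\setminus U$ of codimension at least two. So it is a filtration $\eta$ of $\x_0$, with graded object $(A^+,u^+)$.

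The images of the same maps define a holomorphic reduction of $((P_*)_\C,\delbar_{A_*})$ to $G(-\eta)$ over $U$. For $\zeta$ centralized by $L$, write $\zeta_*:=\Ad_k\zeta$. Put $(A_*^-,u_*^-):=\lim_{\theta\to\infty}e^{-i\theta\eta_*}\x_*$.

Let $\iota:=ke^{ib}k'^{-1}$. It is an isomorphism between the two associated $L$-bundles, and it induces the holomorphic maps $f_\lambda:E^\lambda/\ker f_\lambda\to\on{im}f_\lambda$ for all $\lambda\in\D$. The representation $\bigoplus_{\lambda\in\D}\on{im}\Pi_\lambda$ of $L$ is faithful, because its kernel is a normal subgroup that meets the maximal torus trivially. Hence $\iota$ does not depend on the choice of $(k,k')$, and it is holomorphic. That is,
\begin{equation}\label{eq:iotaA}
\iota A^+=A_*^-.
\end{equation}
At almost every point we can apply Lemma \ref{lem:cone}(c) to $x_j=e^{i(\kappa_j-\zeta_j)}k_j'^{-1}u_0$, for which $e^{i\zeta_j}x_j\to k^{-1}u_*$. It gives
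\begin{equation}\label{eq:iotau}
\Phi^\eta(u^+)\le\Phi^{\eta_*}(u_*^-),\quad\text{with equality only if }\iota u^+=u_*^-.
\end{equation}
Finally, $\xi_{t_j}/t_j=\Ad_{k_j}\kappa_j/t_j$ converges boundedly to $\tau_*$ on $U$. By Lemma \ref{lem:times},
\begin{equation}\label{eq:mustar}
\mu(\x_*)=-\tau_*,\qquad|\tau|=m.
\end{equation}

{\sc Step 4}: {\em A weight identity.}\\
For $\lambda\in\D'$, $f_\lambda$ induces a holomorphic isomorphism of line bundles on $U$, and its norm is $e^{\lambda(b)}$. Hence
\begin{equation}\label{eq:PL}
\Delta\lambda(b)=\lan\Lambda F_{A^+},\lambda\ran-\lan\Lambda F_{A_*^-},\lambda_*\ran\quad\text{on }U.
\end{equation}
Apply \eqref{eq:mono} to the filtrations $\lambda$ and $-\lambda_*$. It shows that the right-hand side is bounded below. Also $\lambda(b)$ is bounded above. By Proposition \ref{prop:cx}(b), equation \eqref{eq:PL} holds on $M$ after adding to its right-hand side a non-negative measure $\mathfrak m_\lambda$ supported on $M\setminus U$.

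Now integrate over $M$ and sum with the coefficients \eqref{eq:pos}. Use \eqref{eq:mono} for $-\eta_*$, and note that $\lan\mu(\x_*),\eta_*\ran=-\lan\tau,\eta\ran$ by \eqref{eq:mustar}. For every $\eta\in\cc$ we obtain
\begin{equation}\label{eq:identity}
\begin{split}
-\lan\tau,\eta\ran-w(\eta)={}&\sum_{\lambda\in\D'}c_\lambda\mathfrak m_\lambda(M)
+\int_M\int_0^\infty|d_{e^{-i\theta\eta_*}A_*}\eta_*|^2\,d\theta\\
&+\int_M\big(\Phi^{\eta_*}(u_*)-\Phi^{\eta_*}(u_*^-)\big)
+\int_M\big(\Phi^{\eta_*}(u_*^-)-\Phi^\eta(u^+)\big).
\end{split}
\end{equation}
All four terms on the right are non-negative.

{\sc Step 5}: {\em The four terms vanish.}\\
By \eqref{eq:identity} and the linearity of $w$ on $\ol\cc$, we have $w(\tau)\le-m^2$. Lemma \ref{lem:filt}(a), applied with $g=g_t$ as $t\to\infty$, gives $w(\zeta)\ge-m|\zeta|$ for every filtration $\zeta$. Hence $w(\tau)=-m^2$, and for $\eps>0$
$$\eps\,w(\eta)=w(\tau+\eps\eta)+m^2\ge-m\big(|\tau+\eps\eta|-|\tau|\big).$$
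Dividing by $\eps$ and letting $\eps\to0$ gives $w(\eta)\ge-\lan\tau,\eta\ran$, also when $m=0$. So both sides of \eqref{eq:identity} are zero. We conclude that all $\mathfrak m_\lambda$ vanish, that $A_*=A_*^-$ and that $u_*=u_*^-$. By \eqref{eq:iotaA} and \eqref{eq:iotau}, $\x_*=\iota\gr_\eta\x_0$ almost everywhere.

Put $\sigma:=\Ad_{k'}b$, so that $\iota=(kk'^{-1})e^{i\sigma}$ is the polar decomposition. Then $\sigma\in W^{2,p}_\loc(U)$ and $[\sigma,\eta]=0$. By \eqref{eq:mustar}, $\mu(e^{i\sigma}\gr_\eta\x_0)=-\tau$.

{\sc Step 6}: {\em Growth and regularity of $\sigma$.}\\
Let $\lambda\in\D'$. Near any point of $M$, the annihilator of $\ker f_\lambda$ is generated by a holomorphic section $e$ of $(E^\lambda)^*$ whose zeros lie in $S$. By the {\L}ojasiewicz inequality, $|\log|e||\le C\varphi$. Off $S$ we have $\Delta\log|e|=\lan\Lambda F_{A^+},\lambda\ran$, and by \eqref{eq:cut} this holds across $S$ in the sense of distributions. By Step 5, the distributional Laplacian of $\lambda(b)-\log|e|$ is the bounded function $-\lan\Lambda F_{A_*},\lambda_*\ran$. So this difference is locally bounded, and $|\lambda(b)|\le C\varphi$.

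Split $b=b_0+b_1$ into its components in the center and in the semisimple part of the Lie algebra of $L$. Since $\D'$ spans the center, $|b_0|\le C\varphi$. The sum $\lambda_1$ of all elements of $\D$ is strictly dominant, and $b_1$ is dominant for $L$. Therefore
$$c|b_1|\le\lambda_1(b_1)=\lambda_1(b)-\lambda_1(b_0)\le C\varphi,$$
where we used that every $f_\lambda$ is bounded. Thus $|\sigma|=|b|\le C\varphi$.

Now apply Lemma \ref{lem:geod}(b) and (c) to the connections $A^+$ and $e^{i\sigma}A^+$ on $U$. The set $M\setminus U$ has zero capacity, and $\sigma$ is locally bounded on $M\setminus S$. Using cut-off functions whose gradients tend to zero in $L^2$, we find that $\sigma\in W^{1,2}_\loc(M\setminus S)$. The same cut-off functions show that the equation $\Lambda F_{e^{i\sigma}A^+}=-\tau-\Phi(e^{i\sigma}u^+)$ for the metric $e^{2i\sigma}$ holds weakly on $M\setminus S$. Its right-hand side is bounded, so Proposition \ref{prop:bs} gives $\sigma\in W^{2,p}_\loc(M\setminus S)$.
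\end{proof}

\section{Convergence}\label{sec:conv}

In this section $\eta$ is an arbitrary HNS filtration of $\x_0$, with $\tau$ and $\sigma$ as in Definition \ref{def:hns}. On $M\setminus S$ we put
\begin{equation}\label{eq:model}
\begin{gathered}
\x^\sigma=(A^\sigma,u^\sigma):=e^{i\sigma}\gr_\eta\x_0,\\
\varpi_\infty:=\varpi(\x_0)+dd^c\big(-\psi+\Psi(u^+,e^{i\sigma})\big).
\end{gathered}
\end{equation}
The function $\Psi(u^+,e^{i\sigma})$ is locally bounded on $M\setminus S$.

\subsection{Approximate flow lines}
We push $\x_0$ far in the direction $\eta$, and further still near $S$. For $R\ge1$ put $\varphi_R:=\max(R,\varphi)$. Fix a smooth convex function $\vartheta$ with $\vartheta(r)=0$ for $r\le-1$ and $\vartheta(r)=r$ for $r\ge1$. For a large constant $N$, define on $M\setminus S$
$$\ell:=N\big(R+\vartheta(\varphi-R)\big),\qquad
\y_t:=e^{i(\sigma+\ell\eta+t\tau)}\x_0,\qquad
\eps_t:=|\mu(\y_t)+\tau|.$$
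Then $N\varphi_R\le\ell\le2N\varphi_R$. Since $\y_t=e^{it\tau}\y_0$, the function $\eps_t$ measures the failure of $\y_t$ to solve \eqref{eq:flow}.

\begin{proposition}\label{prop:test}
If $N$ is large enough, the following hold.
\begin{enumerate}
\item[(a)] $\int_M\eps_t\varphi_R\le Ce^{-R}$ for all $t\ge0$, where $C$ is independent of $R$ and $t$.
\item[(b)] Let $R\to\infty$ with $0\le t\le e^R$. On compact subsets of $M\setminus S$, the connection of $\y_t$ converges to $A^\sigma$ in $W^{1,p}$, its section converges to $u^\sigma$ in $L^2$, and $\varpi(\y_t)\rightharpoonup\varpi_\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, the constants in exponents are independent of $N$. Write $d\sigma$ for $d_{A^+}\sigma$. We know that $\Lambda F_{A^\sigma}$ is bounded and that $|\sigma|\le C\varphi$. Apply Lemma \ref{lem:geod}(b) and (c) to $A^+$ and $A^\sigma$, with $\chi=e^{-C\varphi}\chi_r$. Together with \eqref{eq:poly}, this shows that
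\begin{equation}\label{eq:dsigma}
e^{-C\varphi}|d\sigma|\in L^2(M).
\end{equation}

Put $g=e^{i(\sigma+\ell\eta+t\tau)}$. The sections $\eta$ and $\tau$ are parallel for $A^\sigma$. So $gA^+=A^\sigma-(d^c\ell)\eta$, and $\Lambda F_{gA^+}=\Lambda F_{A^\sigma}-(\Delta\ell)\eta$. Moreover $gA_0=gA^++\gamma$, where $\gamma^{0,1}=\Ad_g\beta$ and
$$\partial_{gA^+}\gamma^{0,1}=\Ad_g\big(\partial_{A^+}\beta+[\,e^{-2i\sigma}\partial_{A^+}e^{2i\sigma}+2i(\partial\ell)\eta,\ \beta\,]\big).$$
The expression in parentheses takes values in $\uu$. On $\uu$ the operator $\Ad_g$ has norm at most $e^{C\varphi-c\ell}$, because $\tau$ lies in the closure of the cone of $\eta$. By \eqref{eq:poly},
\begin{equation}\label{eq:errA}
|\Lambda F_{gA_0}-\Lambda F_{A^\sigma}|\le C|\Delta\ell|+Ce^{C\varphi-c\ell}(1+|d\sigma|).
\end{equation}

For the section we use Lemma \ref{lem:cone}(b). Distances in $X$ are bounded, so we may raise its estimate to a small power. With $\delta$ as in Lemma \ref{lem:filt}(b), we get
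\begin{equation}\label{eq:erru}
\dist(e^{i(\ell\eta+t\tau)}u_0,u^+)\le Ce^{\delta\psi-c\ell},\qquad
\dist(gu_0,u^\sigma)\le Ce^{C\varphi-c\ell}e^{\delta\psi}.
\end{equation}
Since $\mu(\x^\sigma)=-\tau$, we conclude that
$$\eps_t\le C|\Delta\ell|+Ce^{C\varphi-cN\varphi_R}(1+|d\sigma|+e^{\delta\psi}).$$
The first term is supported in $\{\varphi\ge R-1\}$ and is bounded by $Ce^{2\varphi}$. It contributes at most $CRe^{-2R}$ to the integral in (a). For large $N$ the second term contributes at most $Ce^{-R}$, by \eqref{eq:dsigma} and the integrability of $e^{\delta\psi}$. This proves (a).

On a compact subset of $M\setminus S$ we have $\ell=NR$ for large $R$. So $gA^+=A^\sigma$ and $\gamma\to0$ in $W^{1,p}$, and the sections converge by \eqref{eq:erru}. By the cocycle identity,
$$\Psi(u_0,g)=\Psi(u_0,e^{i\ell\eta})+\int_0^t\Phi^\tau(e^{i(\ell\eta+t'\tau)}u_0)\,dt'
+\Psi(e^{i(\ell\eta+t\tau)}u_0,e^{i\sigma}).$$
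The first term minus the constant $\ell H$ converges to $-\psi$ in $L^1$. By \eqref{eq:erru}, the second term differs from $t\Phi^\tau(u^+)$ by at most $Ce^{R-cNR}$ in $L^1$, and $t\Phi^\tau(u^+)$ is constant almost everywhere. The third term converges in $L^1$ to $\Psi(u^+,e^{i\sigma})$. Now \eqref{eq:pot} gives $\varpi(\y_t)\rightharpoonup\varpi_\infty$.
\end{proof}

We fix such an $N$. Given $T\ge2$, we always take $R=2\log T$. Then
\begin{equation}\label{eq:sizes}
\begin{gathered}
\Mod{\rho(\x_0,\y_0)}_{L^2}\le C\log T,\qquad\int_M\eps_t\varphi_R\le CT^{-2},\\
\rho(\x_t,\y_{t'})\le CT\varphi_R\quad\text{for }t,t'\in[0,T].
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:track}{\rm(The flow follows the approximate flow line)}
Let $Q_t$ be the function $Q$ of Lemma \ref{lem:geod} for the geodesic joining $\y_t$ to $\x_t$. Then
$$\sup_{t\le T}\Mod{\rho(\x_t,\y_t)}^2_{L^2}+\int_0^T\!\!\int_MQ_t\,dt\le C(\log T)^2.$$
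Moreover, if $g_T=k_Te^{is_T}$ then $\Mod{s_T-T\tau}_{L^2}\le C\log T$. In particular $|\tau|=m$.
\end{lemma}

\begin{proof}
Write $\x_t=ke^{is}\y_t$. By \eqref{eq:first} and Lemma \ref{lem:geod}(a),
$$\hh(\partial_t-\Delta)|s|^2+Q_t=-\lan\mu(\y_t)+\tau,s\ran\le\eps_t|s|\quad\text{on }M\setminus S.$$
Multiply by $\chi_r$, integrate, and let $r\to\infty$. The Laplacian term disappears by \eqref{eq:cut}. By \eqref{eq:sizes}, $\int_0^T\int_M\eps_t|s|\le C$, and the first estimate follows. It implies $\Mod{\rho(\x_T,e^{iT\tau}\x_0)}_{L^2}\le C\log T$. The inverse of the exponential map of $K\backslash G$ does not increase distances, which gives the second estimate. Finally $\Mod{s_T}_{L^2}/T\to m$ by Lemma \ref{lem:times}.
\end{proof}

\subsection{Finite length of flow lines}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Fix $T\ge2$ and write $\y_0=ke^{is}\x_T$. Put $\y^r:=e^{i\chi_rs}\x_T$. This pair is obtained from $\x_0$ by a complex gauge transformation of class $W^{2,p}$ on all of $M$, so $\M(\y^r)$ is defined. As $r\to\infty$, $\rho(\y^r,\y_0)=(1-\chi_r)|s|$ tends to zero in $L^2$.

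{\sc Step 1}: {\em We have $\limsup_{r\to\infty}\big(\M(\y^r)-\M(\x_T)\big)\le\int_M(m+\eps_0)|s|$.}\\
Write $\chi=\chi_r$, and let $q$ and $Q$ refer to the geodesic $e^{i\theta s}\x_T$. For the geodesic $e^{i\theta\chi s}\x_T$ the corresponding function is
$$\chi^2q(\theta\chi)+\chi\lan d\chi,d|s|^2\ran+|s|^2|d\chi|^2.$$
Insert this into \eqref{eq:M}. After an integration by parts, the last two terms contribute $o(1)$ by \eqref{eq:cut}. The first contributes the integral over $M$ of $\int_0^\chi(\chi-\theta)q(\theta)\,d\theta$, which is at most $\chi Q$. By Lemma \ref{lem:geod}(a) and \eqref{eq:cut},
\begin{align*}
\M(\y^r)-\M(\x_T)&\le\int_M\chi\big(\lan\mu(\x_T),s\ran+Q\big)+o(1)\\
&=\int_M\chi\lan\mu(e^{is}\x_T),s\ran+o(1).
\end{align*}
It remains to note that $|\mu(e^{is}\x_T)|=|\mu(\y_0)|\le|\tau|+\eps_0=m+\eps_0$.

{\sc Step 2}: {\em Decay of the vortex functional.}\\
By \eqref{eq:first} and \eqref{eq:M},
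$$\hh\frac d{dt}\Mod{\rho(\x_t,\y^r)}^2_{L^2}\le\M(\y^r)-\M(\x_t).$$
By \eqref{eq:diss} and the monotonicity of $a$,
$$\hh T^2a(T)^2\le\int_0^Tt\,a(t)^2\,dt=\int_0^T\big(\M(\x_t)-\M(\x_T)\big)\,dt.$$
Combine these two inequalities, let $r\to\infty$, and use Step 1:
\begin{align*}
\hh T^2a(T)^2&\le T\int_M(m+\eps_0)|s|+\hh\Mod{\rho(\x_0,\y_0)}_{L^2}^2-\hh\Mod s^2_{L^2}\\
&\le\hh T^2m^2+\hh\Mod{\rho(\x_0,\y_0)}^2_{L^2}+T\int_M\eps_0|s|.
\end{align*}
By \eqref{eq:sizes}, this gives $a(T)^2-m^2\le CT^{-2}(\log T)^2$.

{\sc Step 3}: {\em Finite length.}\\
By \eqref{eq:diss} and Step 2,
\begin{equation}\label{eq:dyadic}
\int_T^{2T}\Mod{\dot\x}^2_{L^2}\,dt\le CT^{-2}(\log T)^2.
\end{equation}
So the flow line has length at most $CT^{-1/2}\log T$ on $[T,2T]$. Summing over $T=2^jt$, $j\ge0$, finishes the proof.
\end{proof}

\subsection{Unique limit of heat flow}
By Lemma \ref{lem:track}, for each $T\ge2$ we can choose a time $t(T)\in[T/2,T]$ with
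\begin{equation}\label{eq:goodt}
\int_MQ_{t(T)}\le C\,\frac{(\log T)^2}{T}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Part (a) is Proposition \ref{prop:exist}.

(b) Let $t=t(T)$ and $T\to\infty$. By \eqref{eq:goodt} and Lemma \ref{lem:geod}(c), there are unitary gauge transformations $k^T$ on $M\setminus S$ such that the $L^2$ distance between $(k^T)^{-1}\x_t$ and $\y_t$ tends to zero. By Proposition \ref{prop:test}(b), $(k^T)^{-1}\x_t\to\x^\sigma$ in $L^2_\loc$. By Theorem \ref{thm:conv}, $\x_t\to\x_\infty$ in $L^2$. So $dk^T$ is bounded in $L^2_\loc$. A subsequence of $k^T$ converges weakly in $W^{1,2}_\loc$ and almost everywhere, and its limit $k$ satisfies $k\x^\sigma=\x_\infty$.

Now let $g\in\G$. With the notation of \eqref{eq:transport}, write $e^{i\sigma}e^{-i\sigma_g}=k'e^{i\sigma'}$ in $L$. Then $|\sigma'|\le|\sigma|+C$. So $\eta_g$, with the section $\Ad_k\sigma'$, is an HNS filtration of $g\x_0$. The pair \eqref{eq:model} attached to it is unitarily equivalent to $\x^\sigma$. Hence the flows of $\x_0$ and $g\x_0$ have equivalent limits.

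(c) The estimate for $s_t$ and the equality $|\tau|=m$ are in Lemma \ref{lem:track}. They show that $\tau=\lim s_t/t$ is the same for all HNS filtrations. So $w(\tau)=-m^2$ by Proposition \ref{prop:exist}. Lemma \ref{lem:filt}(a) now gives both $m=\inf_g\Mod{\mu(g\x_0)}_{L^2}$ and $w(\zeta)\ge-m|\zeta|$.

It remains to show that a filtration $\zeta$ with $|\zeta|=m$ and $w(\zeta)=-m^2$ equals $\tau$. Write $\zeta=\sum c_\lambda\lambda$, where $c_\lambda\ge0$ and the $\lambda$ are dominant characters of the centralizer of $\zeta$. At each point let $e_\lambda\in E^\lambda$ be a unit vector in the highest weight line determined by $\zeta$. Define the Busemann function
$$B(g):=-\sum c_\lambda\log|(g^*)^{-1}e_\lambda|.$$
Jensen's inequality gives $B(ke^{is})\le\lan s,\zeta\ran$. The vector $(g^*)^{-1}e_\lambda$ spans the highest weight line determined by $\zeta_g$, so $\partial_tB(g_t)=-\lan\mu(\x_t),\zeta_{g_t}\ran$. By Lemma \ref{lem:filt}(a),
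$$\int_M\lan s_t,\zeta\ran\ge\int_MB(g_t)\ge-t\,w(\zeta)=tm^2.$$
Dividing by $t$ and letting $t\to\infty$, we get $\int_M\lan\tau,\zeta\ran\ge m^2$. Since $|\tau|=|\zeta|=m$, this forces $\zeta=\tau$.
\end{proof}

\subsection{The bubbling set}

\begin{proposition}\label{prop:currents}
As $t\to\infty$, we have $\varpi(\x_t)\rightharpoonup\varpi_\infty$ and $\Theta(\x_t)\rightharpoonup\Theta(\x^\sigma)$ as currents on $M\setminus S$.
\end{proposition}

\begin{proof}
By \eqref{eq:var}, \eqref{eq:dbound} and \eqref{eq:energy}, the pairing of $\partial_t\varpi(\x_t)$ or $\partial_t\Theta(\x_t)$ with a fixed test form is at most $C\Mod{\dot\x_t}_{L^2}$. So both currents converge, by Theorem \ref{thm:conv}. We compute their limits along the times $t=t(T)$ of \eqref{eq:goodt}.

Write $\y_t=ke^{is}\x_t$, and work on a compact subset of $M\setminus S$. There $\sigma$ is of class $C^1$, so $\mu(\y_t)$ is bounded independently of $T$ by \eqref{eq:errA}. Hence $\Delta|s|\ge-C$ by Lemma \ref{lem:geod}(b). The mean value inequality and Lemma \ref{lem:track} give $|s|\le C\log T$. By Lemma \ref{lem:geod}(c), the integral of $q(0)$ over the compact set is at most $C(\log T)^3/T$. Lemma \ref{lem:geod}(d) and \eqref{eq:energy} now show that $\varpi(\x_t)-\varpi(\y_t)$ and $\Theta(\x_t)-\Theta(\y_t)$ tend weakly to zero. The limits of $\varpi(\y_t)$ and $\Theta(\y_t)$ are given by Proposition \ref{prop:test}(b).
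\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bubble}]
(a) If $n=1$, then $F_{A_t}$ is bounded. Let $n\ge2$ and $z\notin S$. By \eqref{eq:cw}, Proposition \ref{prop:currents} and the bound on $\Lambda F_{A_t}$,
$$\limsup_{t\to\infty}\int_{B_r(z)}|F_{A_t}|^2\le Cr^{2n}+\int_{B_{2r}(z)}|F_{A^\sigma}|^2.$$
The right-hand side is $o(r^{2n-4})$, because $F_{A^\sigma}\in L^p_\loc$. Now apply Proposition \ref{prop:uh}.

(b) Let $z\notin S$, and let $\nu(z)$ be the Lelong number of $dd^c(-\psi)$ at $z$. We claim that, for a constant $\eps_1>0$ independent of $z$, the following are equivalent:
\begin{center}
(i) $\psi(z)<\infty$;\qquad (ii) $\nu(z)<\eps_1$;\qquad (iii) $z$ is not a bubbling point.
\end{center}
Condition (i) implies $\nu(z)=0$, and hence (ii).

Assume (ii), and let $t_j\to\infty$. By (a) and Proposition \ref{prop:frame}, on a fixed ball about $z$ the pair $\x_{t_j}$ is unitarily equivalent to $\tilde g_j(d,v_j)$. Here $\tilde g_j^{\pm1}$ is bounded in $W^{2,p}$ and $v_j$ is a holomorphic map to $X$. By \eqref{eq:pot},
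$$v_j^*\omega_X=\varpi(\x_{t_j})-dd^c\Psi(v_j,\tilde g_j),$$
and the functions $\Psi(v_j,\tilde g_j)$ are uniformly bounded. By Proposition \ref{prop:currents}, a subsequence of $v_j^*\omega_X$ converges to a closed positive current whose local potential differs from $-\psi$ by a bounded function. Its Lelong number at $z$ is therefore $\nu(z)$. So for some small $r$ and all large $j$ in the subsequence, $r^{2-2n}\int_{B_r(z)}|dv_j|^2\le C\eps_1$. If $\eps_1$ is small, Proposition \ref{prop:schoen} bounds $dv_j$ near $z$, and hence also $d_{A_{t_j}}u_{t_j}$. Since the sequence $t_j$ was arbitrary, (iii) follows.

Assume (iii). By (a), $\varpi(\x_t)$ is bounded in $L^p$ near $z$ for large $t$. So $\varpi_\infty$ is in $L^p$ there. By \eqref{eq:model} and elliptic regularity, $\psi$ is essentially bounded near $z$. As $-\psi$ is upper semicontinuous, (i) follows. This proves the claim.

Thus $Z$ is the set of bubbling points in $M\setminus S$, and it equals $\{\nu\ge\eps_1\}$. By Lemma \ref{lem:filt}(b) and Proposition \ref{prop:cx}(d), the set $\{\nu\ge\eps_1\}$ formed on $\tilde M$ is a proper analytic subset. Its image under $\pi$ is analytic by Remmert's theorem, and the union of this image with $S$ is $S\cup Z$.

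(c) Let $z\notin S\cup Z$. For each large $t_1$, use Proposition \ref{prop:frame} at time $t_1$ to write $\x_t=\tilde g_t(d,v)$ on a fixed ball about $z$, for $t\in[t_1,t_1+2]$. By (b), $dv$ is bounded independently of $t_1$. Since $v$ is holomorphic, so are its higher derivatives on a smaller ball. The transformations $\tilde g_t^{\pm1}$ are bounded because $\mu$ is. By the discussion of \eqref{eq:h}, all covariant derivatives of $F_{A_t}$, $d_{A_t}u_t$ and $\dot\x_t$ are bounded near $z$, uniformly for large $t$. On a smaller ball, interpolation gives
$$\sup|\nabla_{A_t}^j\dot\x_t|\le C_j\Mod{\dot\x_t}_{L^2}^{3/4}\qquad(j\ge0).$$
By \eqref{eq:dyadic} and H\"older's inequality, the integral of the right-hand side over $[T,2T]$ is at most $C_jT^{-1/8}\log T$. So it is integrable in time. By induction on $j$, $\x_t$ converges in $C^j$ near $z$. Also $\dot\x_t\to0$, so $d_{A_\infty}\mu(\x_\infty)=0$ and $\mu(\x_\infty)_{u_\infty}=0$.

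(d) The forms $\omega_X(d_{A_t}u_t,d_{A_t}u_t)$ and $\varpi(\x_t)$ have bounded mass. By (a), their difference is bounded in $L^p_\loc(M\setminus S)$. So every weak limit of the former has the same restriction to $Z$ as $\varpi_\infty$. Off $Z$, the limit is given by (c).

It remains to restrict \eqref{eq:model} to $Z$. The current $dd^c\Psi(u^+,e^{i\sigma})$ has measure coefficients and a locally bounded potential, so it puts no mass on $Z$. To see this, choose locally a holomorphic function $f\not\equiv0$ vanishing on $Z$. Test against cut-off functions $\chi(r^{-1}\log|f|)$ equal to one near $\{f=0\}$. As $r\to\infty$ these tend to zero in $L^1$, together with their images under $d$ and $dd^c$. Finally, the restriction of $dd^c(-\psi)$ to $Z$ is $\sum\nu_j[Z_j]$ by Proposition \ref{prop:cx}(d), and $\nu_j\ge\eps_1$ by (b).
\end{proof}

\section{Heat flow on vector space target}\label{sec:vs}

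\begin{proof}[Proof of Theorem \ref{thm:vs}]
Let $V$ be the representation. Then $\Phi=\Phi_0+\zeta_0$, where $\Phi_0^\xi(v)=\hh\lan i\xi v,v\ran$ and $\zeta_0$ is central. By hypothesis, either $\zeta_0=0$ or $|\Phi_0(v)|\ge c|v|^2$. So there is $r_0>\sup|u_0|$ such that $\lan\Phi_0(v),\Phi(v)\ran\ge0$ for $|v|\ge r_0$.

We compactify $V$ without changing it on the ball of radius $2r_0$. Choose a smooth function $f$ on $\R$ with $f',f''>0$, such that $f(r)=e^{2r}/4$ for $r\le\log2r_0$ and $f(r)=C_1\log(1+e^{2r})+C_2$ for large $r$. Then $dd^cf(\log|v|)$ extends to a $K$-invariant K\"ahler form on $\P(V\oplus\C)$. It has a moment map that agrees with $\Phi$ on the ball. Run the flow with this compact target. As long as $u_t$ stays in the ball, the Weitzenb\"ock formula gives
$$(\partial_t-\Delta)|u|^2=-2|d_Au|^2-4\lan\Phi_0(u),\Phi(u)\ran.$$
By the maximum principle $|u_t|\le r_0$ for all $t$. So this is also the flow with target $V$, and the three theorems apply to it. The maps $v_j$ in the proof of Theorem \ref{thm:bubble}(b) are now bounded holomorphic maps to $V$. By the Cauchy estimates there are no bubbling points off $S$, and $Z$ is empty.
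\end{proof}

\appendix
\section{Some analytic results}

The first result is due to Uhlenbeck; see \cite[Section 5]{UY} and the account in \cite[Theorem 12]{Do:Uh}. Its second part follows from the first by a covering argument and \cite{Uh}.

\begin{proposition}\label{prop:uh}{\rm(Compactness for integrable connections)}
Consider smooth integrable connections on $P$ with $|\Lambda F_A|\le C_0$. There are $\eps,r_0>0$ with the following property. If $r\le r_0$ and $r^{4-2n}\int_{B_r(z)}|F_A|^2\le\eps$, then $F_A$ is bounded in $L^p$ on a smaller ball about $z$. The smaller ball and the bound do not depend on $A$.

Consequently, let $A_j$ be a sequence of such connections with $\Mod{F_{A_j}}_{L^2}$ bounded. Then a subsequence converges modulo gauge, weakly in $W^{1,p}_\loc$, to an integrable connection on a $K$-bundle over $M\setminus\Sigma$. The set $\Sigma$ is closed, has finite $(2n-4)$-dimensional Hausdorff measure, and is empty if $n=1$.
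\end{proposition}

The next result combines Uhlenbeck's gauge theorem \cite{Uh} with the integrability theorem for $\delbar$-operators, see \cite[Section 2.2]{DK}.

\begin{proposition}\label{prop:frame}{\rm(Holomorphic trivializations)}
Let $A$ be an integrable $W^{1,p}$ connection on a ball, with $\Mod{F_A}_{L^p}\le C_0$. On a smaller concentric ball, $A$ is unitarily equivalent to the transform of the trivial connection by a $G$-valued map $g$, with $g^{\pm1}$ bounded in $W^{2,p}$. The smaller ball and the bound do not depend on $A$.
\end{proposition}

\begin{proposition}\label{prop:bs}{\rm(Regularity of bounded metrics, \cite[Proposition 1]{BS})}
Let $h$ be a positive Hermitian matrix function of class $W^{1,2}$ on an open subset of a K\"ahler manifold. Suppose that $h$ and $h^{-1}$ are bounded, and that $\Lambda\delbar(h^{-1}\partial h)$ is weakly equal to a bounded function. Then $h\in C^{1,\alpha}_\loc$ for some $\alpha>0$, and hence $h\in W^{2,p}_\loc$. The interior estimates depend on $h$ only through these three bounds.
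\end{proposition}

Holomorphic maps between K\"ahler manifolds are harmonic, so the following applies to them.

\begin{proposition}\label{prop:schoen}{\rm(Small energy estimate, \cite[Theorem 2.2]{Schoen})}
There are $\eps,r_0,C>0$, depending only on $M$ and $X$, with the following property. If $r\le r_0$ and $v:B_r(z)\to X$ is a smooth harmonic map with $r^{2-2n}\int_{B_r(z)}|dv|^2\le\eps$, then $|dv|\le C/r$ on $B_{r/2}(z)$.
\end{proposition}

For (a) below see Shiffman \cite{Shiffman}, whose slicing argument reduces it to Levi's theorem. Part (b) is classical potential theory. Part (c) is due to Skoda and (d) to Siu \cite{Siu}; both are in \cite{Dem}.

\begin{proposition}\label{prop:cx}{\rm(Extension theorems and Lelong numbers)}
\begin{enumerate}
\item[(a)] On a complex manifold of dimension $n\ge2$, meromorphic functions extend across closed sets of zero $(2n-3)$-dimensional Hausdorff measure.
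\item[(b)] A closed subset of $M$ of $\sigma$-finite $(2n-2)$-dimensional measure is polar and has zero capacity. A function on its complement that is bounded above and satisfies $\Delta f\ge-C$ is integrable, and satisfies the same inequality on $M$ in the sense of distributions.
\item[(c)] If $f$ is quasi-plurisubharmonic on a compact complex manifold, then $e^{-\delta f}$ is integrable for some $\delta>0$.
\item[(d)] For such $f$ and any $\eps>0$, the set where $dd^cf$ has Lelong number at least $\eps$ is a proper analytic subset. The restriction of $dd^cf$ to a proper analytic subset is $\sum\nu_j[Z_j]$, where the $Z_j$ are its components of codimension one and the $\nu_j$ are the generic Lelong numbers along them.
\end{enumerate}
\end{proposition}

\end{document}
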